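# Complete Sobolev metrics on spaces of immersions and embeddings of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns reparametrization-invariant Sobolev metrics on the space of immersions of a closed $m$-manifold into a Riemannian manifold of bounded geometry. For every real order $k>m/2+1$, we give explicit mean-curvature weighted metrics that are metrically and geodesically complete and admit minimizing geodesics and optimal reparametrizations. This proves a conjecture of Bauer, Maor and Wirth, which is a precise form of a conjecture of Mumford. The main step is a bound on the derivative of the velocity with a constant that does not depend on the shape. Adding a norm on ambient vector fields gives the same results for embeddings.

## 1. Introduction

We consider shapes described by immersions $f:M\to N$, where $M$ is a closed manifold of dimension $m$. Their velocities are measured in a Sobolev norm built from the geometry that $f$ induces on $M$. This norm changes with the shape, and the basic question is whether a shape can degenerate along a path of finite length.

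Mumford conjectured around 2013 that metrics of high enough order are geodesically complete (see [6]). For curves, this was proved by Bruveris, Michor and Mumford [9]. Their result was extended to metric completeness [8], to manifold-valued curves at integer order [5], and to curves in $\mathbb R^d$ at real order [4]. Bauer, Maor and Wirth [6] then treated surfaces in $\mathbb R^d$ at integer order, using mean curvature weights and the Michael–Simon inequality.

The authors of [6] conjectured that such metrics exist for all $m$, all $N$ of bounded geometry and all real $k>m/2+1$. They identified curved targets and fractional orders as the difficult cases, and also asked for complete metrics on embedded surfaces. For embedded curves and $3/2<k<2$, such a metric is constructed in [12], where a higher-dimensional sequel is announced. Maier [20] obtains complete conformal changes of arbitrary strong metrics, but leaves open whether invariance can be retained.

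Our approach comes from the growth model of Hsieh, Arguillère, Charon and Younes [16]. Their long-time existence proof combines two ingredients. First, as in the diffeomorphic framework [23], velocities belong to a Hilbert space that controls their derivatives with a *fixed* constant. Second, the diffusion operator on the moving shape is pulled back to a reference domain, where it is estimated uniformly over bounded deformations.

We apply this scheme to intrinsic metrics, defined through a diffusion operator on the shape. Proposition 1 supplies the fixed constant, and hence $C^1$ bounds along paths of finite length. We then pull the operator back to small balls of $M$ and control the $H^k$ norm one scale at a time. This proves the conjecture (Theorem 1). Adding an ambient norm, as in [16] and in the hybrid metrics of [22], answers the question on embeddings (Theorem 2).

Several other tools are borrowed. The use of Michael–Simon inequalities and the passage from bounds on metric balls to completeness follow [6, 8]. The holonomy argument for curves comes from [5]. Smooth dependence of fractional Laplacians on the geometry was established in [1, 3], and rescaling methods for operators with Sobolev coefficients are developed in [15]. The propagation of regularity is that of Ebin and Marsden [13]. Our fractional inequality involves spectral powers and the classical mean curvature, and differs from the nonlocal Michael–Simon inequality studied in [11, 18].

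## 2. General framework and main theorems

### 2.1 Notation

**Manifolds and immersions.** Let $M$ be a closed connected manifold of dimension $m\ge1$, with a fixed smooth metric $g_0$ of injectivity radius greater than $4$. Let $N$ be a complete Riemannian manifold of dimension greater than $m$, with bounded sectional curvature and positive injectivity radius. This includes all manifolds of bounded geometry. We regard $N$ as a closed subset and Riemannian submanifold of some $\mathbb R^D$ [21].

Fix a real number $k>m/2+1$, put $s=k-1$, and fix an integer $n\ge\max(2,s/2)$. For $l\in[k,\infty]$, let $\mathcal I^l$ be the set of immersions $M\to N$ of class $H^l$. Then $\mathcal I^k$ is a smooth submanifold of $H^k(M,\mathbb R^D)$. Its tangent vectors at $f$ are the $H^k$ sections $h$ of $f^*TN$, and smooth pairs $(f,h)$ are dense in $T\mathcal I^k$.

We write $g_f$, $\mathrm{vol}_f$ and $H$ for the induced metric, volume and mean curvature vector of $f$ in $N$. The corresponding $L^2$ norm is $\|\cdot\|_f$. We set
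$$\mathcal B_\Lambda=\{f\in\mathcal I^k:\ |f|<\Lambda,\ \ \Lambda^{-2}g_0<g_f<\Lambda^2g_0\}.$$
Generic constants $C$ may depend on the fixed data, and subscripts show further dependence.

**Sobolev spaces.** We use three standard facts.

* **(P)** Multiplication $H^\alpha\times H^\beta\to H^\gamma$ is bounded if $\alpha+\beta\ge0$, $\gamma\le\min(\alpha,\beta)$ and $\gamma<\alpha+\beta-m/2$ [7].
* **(C)** For $\sigma>m/2$, left composition with a smooth function is smooth on $H^\sigma$ and Lipschitz on bounded sets.
* **(D)** Let $\sigma>d/2+1$. An $H^\sigma$ map between $d$-manifolds with invertible differential has local inverses of class $H^\sigma$, and right composition with it is locally bounded on $H^\sigma$ [10, 17].

We also need the Michael–Simon inequality in the form given by Hoffman and Spruck.

**Theorem A** [14]. *Let $m\ge2$. There are $v_0,C>0$, depending only on $m$ and $N$, such that for every smooth immersion $f$ and every $C^1$ function $u\ge0$ with $\mathrm{vol}_f(\operatorname{supp}u)\le v_0$,*
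$$\|u\|_{L^{m/(m-1)}(\mathrm{vol}_f)}\le C\int_M(|\nabla u|+|H|u)\,\mathrm{vol}_f .$$

**Connections.** Let $\Pi(y)$ be the orthogonal projection onto $T_yN$, and let $\omega=(2\Pi-1)d\Pi$. Then $d+\omega$ is a metric connection on $N\times\mathbb R^D$ that restricts to the Levi-Civita connection on $TN$. Along $f$,
$$\nabla h=dh+\omega(f)(df)\,h. \tag{1}$$
Together with $g_f$, it induces a metric connection $\nabla$ on the bundle $E=T^*M\otimes\mathbb R^D$. This bundle does not depend on $f$.

**Paths.** Paths are of class $H^1$ in time, and their energy is the integral of the squared speed. A metric on $\mathcal I^k$ is *strong* if it is equivalent to the $H^k$ norm on each tangent space. For smooth strong metrics, the distance induces the manifold topology, the geodesic flow is smooth, energy minimizers are geodesics, and metric completeness implies geodesic completeness [19, Chapters VII–VIII].

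### 2.2 Metrics on shapes

**Weighted Sobolev metrics.** Let $L_f=1+\nabla^*\nabla+a|H|^2$ be the self-adjoint operator on sections of $E$ associated with the form
$$\mathcal E_f(T,S)=\int_M\big(\langle\nabla T,\nabla S\rangle+(1+a|H|^2)\langle T,S\rangle\big)\,\mathrm{vol}_f .$$
Sections 3.3 and 3.4 justify this definition for nonsmooth $f$. Our metric is
$$G_f(h,h)=\int_M\Big(|h|^2+b\,|H|^q|\nabla h|^2+\big|L_f^{(k-1)/2}\nabla h\big|^2\Big)\mathrm{vol}_f . \tag{2}$$
We assume the following on the weights.

* If $m=1$, then $a=b=0$.
* If $m\ge2$, then $a,b\ge0$ and $a+b>0$. When $b>0$, the exponent $q$ is an even integer with $m\le q\le2k-2$.

The choice $a=1$, $b=0$ is available for all $m\ge2$ and all $k$.

**Main results.** Let $\mathrm{Diff}^k$ be the group of $H^k$ diffeomorphisms of $M$, or its orientation-preserving subgroup. The shape space $\mathcal S^k=\mathcal I^k/\mathrm{Diff}^k$ carries
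$$\operatorname{dist}([f_0],[f_1])=\inf_{\varphi\in\mathrm{Diff}^k}\operatorname{dist}(f_0,f_1\circ\varphi). \tag{3}$$
Distances between different components are infinite. The six assertions below are those conjectured in [6].

**Theorem 1.** *For every real $k>m/2+1$, formula (2) defines a smooth, strong, $\mathrm{Diff}^k$-invariant metric on $\mathcal I^k$, with the following properties.*

*(a) $\mathcal I^k$ is metrically complete.*

*(b) For every $l\in[k,\infty]$, geodesics with initial data in $T\mathcal I^l$ exist for all time and are smooth curves in $\mathcal I^l$.*

*(c) Any two points in one component of $\mathcal I^k$ are joined by a minimizing geodesic.*

*(d) Formula (3) is a complete distance on $\mathcal S^k$.*

*(e) For two shapes in one component of $\mathcal S^k$, the infimum in (3) is attained.*

*(f) Any two such shapes are joined by a minimizing geodesic of the metric space $\mathcal S^k$.*

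At integer order, one can use covariant derivatives instead.

**Corollary 1.** *Let $m\ge2$, let $k>m/2+1$ be an integer, and let $q\in[m,2k-2]$ be even. Then Theorem 1 also holds for*
$$G'_f(h,h)=\int_M\big(|h|^2+|H|^q|\nabla h|^2+|\nabla^kh|^2\big)\,\mathrm{vol}_f.$$

For surfaces, the term $|H|^4(|\nabla h|^2+|\nabla^2h|^2)$ of [6] can thus be replaced by $|H|^2|\nabla h|^2$.

Finally, let $V=H^\nu(\mathbb R^D,\mathbb R^D)$ with $\nu=k+(D-m)/2$. For an embedding $f$, put
$$G^V_f(h,h)=\min\{\|v\|_V^2:\ v\circ f=h\}.$$

**Theorem 2.** *All assertions of Theorem 1 hold for $G+G^V$ when immersions are replaced by embeddings.*

Section 3 contains the estimates for a fixed immersion. Section 4 applies them along paths to prove Theorem 1 and Corollary 1. Section 5 treats embeddings.

## 3. Analysis with a prescribed immersion

In Sections 3.1 and 3.2, the immersion and the sections along it are smooth. We write $L=L_f$ and $\mathcal E=\mathcal E_f$.

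### 3.1 A shape-independent embedding constant

Let $\lambda\ge0$ and $(\lambda+L)S=T$. At a maximum point of $|S|^2$ we have $\langle\nabla^*\nabla S,S\rangle\ge0$, and so $(\lambda+1)|S|\le|T|$ there. Hence
$$\|\lambda(\lambda+L)^{-1}T\|_\infty\le\|T\|_\infty,\qquad \|L(\lambda+L)^{-1}T\|_\infty\le2\|T\|_\infty . \tag{4}$$
All norms in this subsection are computed with $g_f$.

**Proposition 1.** *There is a constant $c$, independent of $f$, such that $\|\nabla h\|_\infty\le c\,\|h\|_{G_f}$ for all sections $h$ of $f^*TN$.*

*Proof for $m\ge2$.* For a section $T$ of $E$, let
$$\eta^2=\|L^{s/2}T\|_f^2+b\int_M|H|^q|T|^2\,\mathrm{vol}_f.$$
By homogeneity, it suffices to reach a contradiction when $\|T\|_\infty=1$ and $\eta\le\eta_0$, for some $\eta_0\in(0,1]$ independent of $f$.

The set $\Omega=\{|T|\ge1/2\}$ has volume at most $4\eta^2$, because $L\ge1$. For $\tau\in[1/2,1)$, define
$$u=(|T|-\tau)_+,\qquad \Phi=u\,T/|T|,\qquad \mu=\mu(\tau)=\mathrm{vol}_f\{|T|>\tau\}.$$
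The differential of $z\mapsto(|z|-\tau)_+z/|z|$ is symmetric, with eigenvalues in $[0,1]$. Since $\nabla$ is a metric connection, this gives $|\nabla\Phi|^2\le\langle\nabla T,\nabla\Phi\rangle$ almost everywhere. Also $|\Phi|^2\le\langle T,\Phi\rangle$. Therefore
$$\mathcal E(\Phi,\Phi)\le\mathcal E(T,\Phi). \tag{5}$$

For small $\eta_0$, Theorem A applies to $u^2$ and gives
$$\|u\|_{L^{2m/(m-1)}}^2\le C\|u\|_f\|\nabla u\|_f+C\int_M|H|u^2\,\mathrm{vol}_f .$$
If $a>0$, the last term is at most $C\|u\|_f\,\mathcal E(\Phi,\Phi)^{1/2}$. If $b>0$, it is at most $C\|H\|_{L^m(\Omega)}\|u\|^2_{L^{2m/(m-1)}}$. In that case it can be absorbed on the left, because
$$\int_\Omega|H|^m\le\int_\Omega(1+|H|^q)\le4(1+1/b)\eta^2 .$$
In both cases, $|\nabla u|\le|\nabla\Phi|$ and Hölder's inequality $\|u\|_f^2\le\mu^{1/m}\|u\|^2_{L^{2m/(m-1)}}$ yield
$$\|\Phi\|_f^2\le C\mu^{2/m}\,\mathcal E(\Phi,\Phi). \tag{6}$$

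We claim that, for some $\gamma>0$,
$$\|\Phi\|_f\le C\mu^{1/2+\gamma}. \tag{7}$$
Note that $s>m/2\ge1$. If $s\le2$, then (5) and spectral interpolation give
$$\mathcal E(\Phi,\Phi)\le\|L^{s/2}T\|_f\|L^{1-s/2}\Phi\|_f\le\|\Phi\|_f^{s-1}\mathcal E(\Phi,\Phi)^{1-s/2}.$$
Thus $\mathcal E(\Phi,\Phi)^{s/2}\le\|\Phi\|_f^{s-1}$. Combined with (6), this proves (7) with $\gamma=s/m-1/2$.

If $s>2$, choose $p$ with $\max(2,m/2)<p<s$. By the spectral theorem,
$$LT=(n-1)\int_0^\infty S_\lambda\,d\lambda,\qquad S_\lambda=\big(L(\lambda+L)^{-1}\big)^nT,$$
and $\|S_\lambda\|_f\le\min(1,\lambda^{-s/2})$. By (4), $\|S_\lambda\|_\infty\le2^n$. Hence $\|S_\lambda\|_{L^p}\le2^n\min(1,\lambda^{-s/p})$, and integration gives $\|LT\|_{L^p}\le C$. Now (5) implies $\mathcal E(\Phi,\Phi)\le C\mu^{1/2-1/p}\|\Phi\|_f$. Combined with (6), this proves (7) with $\gamma=2/m-1/p$.

We finish with the De Giorgi–Stampacchia iteration. For $\mu_j=\mu(3/4-2^{-j-2})$, Chebyshev's inequality and (7) give $\mu_{j+1}\le C4^j\mu_j^{1+2\gamma}$. Since $\mu_0\le4\eta_0^2$, we may assume $C\mu_0^{2\gamma}\le2^{-1/\gamma}$. Induction then gives $\mu_j\le2^{-j/\gamma}\mu_0$. So $|T|\le3/4$ everywhere, a contradiction.

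*Proof for $m=1$.* Let $\ell$ be the length of $f$. Let $e^{i\theta_j}$, with $|\theta_j|\le\pi$, be the eigenvalues of parallel transport around $f$ in $TN$. A short loop bounds a geodesic cone of area at most $C\ell^2$, and the curvature of $N$ is bounded. Hence $|\theta_j|\le C\ell^2$ (see [5]). For long loops this bound is trivial.

The complexification of $f^*TN$ has an orthonormal $L^2$ basis of eigenfields of the covariant arclength derivative. They have constant modulus $\ell^{-1/2}$ and eigenvalues $i\xi$, where $\xi=(2\pi p-\theta_j)/\ell$ and $p\in\mathbb Z$. By Cauchy–Schwarz,
$$\|\nabla h\|_\infty^2\le G_f(h,h)\cdot\frac1\ell\sum_{j,p}\frac{\xi^2}{1+\xi^2(1+\xi^2)^s}.$$
For each $j$, the terms with $p\ne0$ have $|\xi|\ge\pi|p|/\ell$. They contribute at most $\int_{\mathbb R}(1+\pi^2x^2)^{-s}dx<\infty$. The term $p=0$ contributes at most $\theta_j^2/\ell^3\le C\min(\ell,\ell^{-3})\le C$. ∎

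Since $|d|h||\le|\nabla h|$, we also obtain
$$\|h\|_\infty\le\big(\mathrm{vol}_f(M)^{-1/2}+c\operatorname{diam}(M,g_f)\big)\|h\|_{G_f}. \tag{8}$$

### 3.2 Bounds at small scales

Here and in Section 3.3 we assume $s>1$, which is automatic when $m\ge2$.

Let $B_\rho\subset\mathbb R^m$ be the ball of radius $\rho$ about the origin. A *window of size* $r\le1$ is a map $w(y)=\exp_x(ry)$, $y\in B_3$, defined using $g_0$ and an orthonormal frame at $x$. For a section $T$ of $E$, let $T^w=r^{-1}w^*T$, viewed as a matrix-valued function. Define the seminorm
$$[T]_r=\sup_w\|T^w-T^w(0)\|_{H^s(B_3)},$$
where the supremum is over windows of size $r$.

**Lemma 1.** *The following hold for $T\in H^s(E)$.*

*(i) For fixed $r$, the norm $\|T\|_\infty+[T]_r$ is equivalent to $\|T\|_{H^s}$.*

*(ii) $[T]_r\le C\sup_w\|T^w\|_{H^s(B_1)}$, with $C$ independent of $r$.*

*(iii) There is $\kappa\in(0,1)$, independent of $r$ and $T$, with $[T]_{\kappa r}\le\frac12[T]_r$.*

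*Proof.* For (i), cover $M$ by finitely many windows. For (ii), cover $w(B_3)$ by a bounded number of sets $w'(B_{1/2})$, with $w'$ of the same size. The derivatives of the transition maps are bounded uniformly in $r$.

For (iii), extend $u=T^w-T^w(0)$ to $\mathbb R^m$ with norm at most $C[T]_r$. Fix $0<\alpha<\min(1,s-m/2)$. Since $u(0)=0$ and $H^s\subset C^\alpha$, we have $|u(\kappa y)|\le C\kappa^\alpha[T]_r$ on $B_3$. The dilation multiplies the homogeneous $H^s$ seminorm by $\kappa^{s-m/2}$. Thus $[T]_{\kappa r}\le C\kappa^\alpha[T]_r$. ∎

We work under the hypothesis
$$f\in\mathcal B_\Lambda,\qquad r\le\varepsilon,\qquad[df]_r<\varepsilon, \tag{9}$$
where $\varepsilon=\varepsilon(\Lambda)\le1$ is small. By Lemma 1, if $f\in\mathcal B_\Lambda$ and $\|f\|_{H^k}\le R$, then (9) holds for some $r$ depending only on $\Lambda$ and $R$.

Let $P=r^2L$ and $F=(df)^w$. The rescaled metric on $B_3$ is $g=F^{\mathsf T}F$. By (9), the pair $(f\circ w,F)$ is $C_\Lambda\varepsilon$-close in $H^s(B_3)$ to its value at $0$. It takes values in a compact set, depending on $\Lambda$, on which $F$ is injective.

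The Christoffel symbols of $g$ and the vector $rH$ are linear in $\partial F$, with coefficients smooth in $(f\circ w,F)$. The rescaled connection is $\partial_j+Z_j$, where $Z_j$ consists of Christoffel symbols and $r\,\omega(f\circ w)F_j$. By (P) and (C), $P$ therefore acts on $T^w$ as
$$-g^{ij}\partial_i\partial_j+X^i\partial_i+Y, \tag{10}$$
and, with norms on $B_3$,
$$\|g^{ij}-g^{ij}(0)\|_{H^s}+\|(X,Z,rH)\|_{H^{s-1}}+\|Y\|_{H^{s-2}}\le C_\Lambda\varepsilon. \tag{11}$$

**Lemma 2.** *Assume (9) with $\varepsilon(\Lambda)$ small enough. Let $\chi,\chi'\in C_c^\infty(B_3)$, with $\chi'=1$ near $\operatorname{supp}\chi$. Then the following hold, with constants depending only on $\Lambda$, $\sigma$ and the cutoffs:*

*(i) $\|\chi T^w\|_{H^\sigma}\le C\big(\|\chi'(PT)^w\|_{H^{\sigma-2}}+\|\chi'T^w\|_{L^2}\big)$ for $1\le\sigma\le s$;*

*(ii) $\|\chi T^w\|_{H^\sigma}\le Cr^{-m/2}\|(1+P)^{\sigma/2}T\|_f$ for $-1\le\sigma\le s$;*

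*(iii) $\|T^w\|_{H^s(B_1)}\le C\big(\|T\|_\infty+r^{s-m/2}\|L^{s/2}T\|_f\big)$.*

*Proof.* (i) Let $P_0=-g^{ij}(0)\partial_i\partial_j$, and let $v$ be supported in $B_3$. The Fourier transform gives $\|v\|_{H^\sigma}\le C\|(1+P_0)v\|_{H^{\sigma-2}}$. By (11) and (P),
$$\|(P-P_0)v\|_{H^{\sigma-2}}\le C_\Lambda\varepsilon\|v\|_{H^\sigma}$$
for $\sigma=1$ and $\sigma=s$, and hence uniformly in between. So $\|v\|_{H^\sigma}\le C\|(1+P)v\|_{H^{\sigma-2}}$ when $\varepsilon$ is small.

By (P), the commutator $[P,\chi]$ maps $H^{\sigma-1}$ to $H^{\sigma-2}$. Taking $v=\chi T^w$ thus gives (i) with $H^{\sigma-1}$ in place of $L^2$. This is the claim for $\sigma=1$. For $\sigma>1$, bound the $H^{\sigma-1}$ norm by the $H^{\max(\sigma-1,1)}$ norm, and iterate with finitely many nested cutoffs.

(ii) For $\sigma=1$, write
$$\partial_j(\chi T^w)=\chi(\partial_j+Z_j)T^w+(\partial_j\chi)T^w-Z_j\chi T^w.$$
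The first two terms are bounded in $L^2$ by the right side of (ii). The last has norm at most $C_\Lambda\varepsilon\|\chi T^w\|_{H^1}$ and is absorbed.

For $\sigma=-1$, take a test function $\phi$. Let $S$ be the section supported in the window with $S^w_i=\chi g_{ij}\phi^j/\sqrt{\det g}$. Then $\int\chi T^w\cdot\phi=r^{-m}\langle T,S\rangle_f$. By (11) and (P),
$$\|(1+P)^{1/2}S\|_f\le Cr^{m/2}\|\phi\|_{H^1},$$
which proves this case by duality. Interpolation covers $[-1,1]$, and (i) passes from $\sigma-2$ to $\sigma$ for $1<\sigma\le s$.

(iii) Let $J=(1+P)^{-1}$, and split $T=T_0+T_1$ with $T_1=(1-J^n)^nT$. Then $T_0=J^nQ(J)T$ for a fixed polynomial $Q$. By (4), $\|P^jT_0\|_\infty\le C\|T\|_\infty$ for $0\le j\le n$. Iterating (i), with $\sigma=1$ whenever an exponent falls in $(0,1)$, gives
$$\|T_0^w\|_{H^s(B_1)}\le C\sum_{j\le n}\|(P^jT_0)^w\|_{L^2(B_3)}\le C\|T\|_\infty.$$
For $T_1$, use (ii) with $\sigma=s$ and the inequality $(1+x)^{s/2}(1-(1+x)^{-n})^n\le Cx^{s/2}$, valid for $x\ge0$. ∎

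**Proposition 2.** *Under (9), with $\varepsilon(\Lambda)$ small enough,*
$$\|h\|_\infty+\|dh\|_\infty+[dh]_r\le C_\Lambda\|h\|_{G_f}. \tag{12}$$
*The constant does not depend on $r$. Consequently,*
$$\|h\|_{H^k}\le C_{\Lambda,R}\|h\|_{G_f}\quad\text{whenever } f\in\mathcal B_\Lambda,\ \|f\|_{H^k}\le R. \tag{13}$$

*Proof.* Proposition 1 and Lemma 2(iii) bound $(\nabla h)^w$ in $H^s(B_1)$ by $C_\Lambda\|h\|_{G_f}$. Since $\partial(h\circ w)=r(dh)^w$, formula (1) gives
$$\|(dh)^w\|_{H^s(B_1)}\le C_\Lambda\big(\|h\|_{G_f}+\|h\|_\infty+r\|(dh)^w\|_{H^s(B_1)}\big).$$
Absorb the last term, and apply (8) and Lemma 1(ii). This proves (12). For (13), choose $r=r(\Lambda,R)$ satisfying (9) and use Lemma 1(i). ∎

### 3.3 Dependence on the immersion

In a fixed chart, $L_f$ has the form (10). Its coefficients depend smoothly on $f\in\mathcal I^k$ in the norms of (11). By (P),
$$f\mapsto L_f\in\mathscr L(H^\sigma,H^{\sigma-2})\quad\text{is smooth for }2-s\le\sigma\le s. \tag{14}$$
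Let $\mathcal H_f^\sigma$ denote the Hilbert scale with norms $\|T\|_\sigma=\|L_f^{\sigma/2}T\|_f$.

**Lemma 3.** *For every $f\in\mathcal I^k$, the form $\mathcal E_f$ is bounded and coercive on $H^1$. Moreover, $\mathcal H_f^\sigma=H^\sigma$ with equivalent norms for $|\sigma|\le s$.*

*Proof.* First let $f\in\mathcal B_\Lambda$ be smooth, with $\|f\|_{H^k}\le R$. Summing Lemma 2(ii) over finitely many windows gives $\|T\|_{H^1}^2\le C\mathcal E_f(T,T)$. Hence $\|T\|_{H^1}\le C\|L_fT\|_{H^{-1}}$. Lemma 2(i) then gives
$$\|T\|_{H^\sigma}\le C_{\Lambda,R}\|L_fT\|_{H^{\sigma-2}},\qquad 1\le\sigma\le s.$$
A norm limit of isomorphisms with uniformly bounded inverses is an isomorphism. By (14) and density, coercivity and the invertibility of $L_f:H^\sigma\to H^{\sigma-2}$ therefore hold for all $f\in\mathcal I^k$.

The scales agree on $[0,1]$ by interpolation. The pairing $\langle\cdot,\cdot\rangle_f$ differs from the fixed $L^2$ pairing by an invertible multiplier of class $H^s$. So agreement at $\sigma\in[0,s]$ implies agreement at $-\sigma$. Finally, $\mathcal H_f^\sigma=L_f^{-1}\mathcal H_f^{\sigma-2}$ extends the agreement from $[-1,1]$ up to $s$. ∎

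**Lemma 4.** *Let $L\ge1$ be self-adjoint, with Hilbert scale $\mathcal H^\sigma$, and let $R_\lambda=(\lambda+L)^{-1}$. Assume $\sigma-2<\tau-2\theta<\tau<\sigma$. Then*
$$\Psi(K)=L^\theta-\frac{\sin\pi\theta}{\pi}\sum_{j\ge1}\int_0^\infty\lambda^\theta R_\lambda(-KR_\lambda)^j\,d\lambda,$$
*with weakly convergent integrals, defines an analytic map from the open unit ball of $\mathscr L(\mathcal H^\sigma,\mathcal H^{\sigma-2})$ to $\mathscr L(\mathcal H^\tau,\mathcal H^{\tau-2\theta})$.*

*Proof.* The resolvent $R_\lambda:\mathcal H^{\sigma-2}\to\mathcal H^\sigma$ has norm at most one. Thus
$$|\langle R_\lambda(KR_\lambda)^ju,v\rangle|\le\|K\|^j\|R_\lambda u\|_\sigma\|R_\lambda v\|_{2-\sigma}.$$
For $|\beta|<1$, we have $\int_0^\infty\lambda^\beta(\lambda+\xi)^{-2}d\lambda=C_\beta\,\xi^{\beta-1}$. By assumption, both $\beta=1-\sigma+\tau$ and $2\theta-\beta$ lie in $(-1,1)$. The spectral theorem gives
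$$\int_0^\infty\lambda^\beta\|R_\lambda u\|_\sigma^2\,d\lambda=C\|u\|_\tau^2,\qquad\int_0^\infty\lambda^{2\theta-\beta}\|R_\lambda v\|^2_{2-\sigma}\,d\lambda=C\|v\|^2_{2\theta-\tau}.$$
By Cauchy–Schwarz, the $j$-th term is a homogeneous polynomial in $K$ of norm at most $C\|K\|^j$. ∎

Apply this with $L=L_f$ and $K=L_{f'}-L_f$, for $f'$ near $f$ and exponents covered by Lemma 3. The formula
$$L^\theta=\frac{\sin\pi\theta}\pi\int_0^\infty\lambda^{\theta-1}(1-\lambda R_\lambda)\,d\lambda$$
holds on $H^\sigma$ for both operators. Expanding $(\lambda+L_{f'})^{-1}$ in a Neumann series shows that $\Psi(K)=L_{f'}^\theta$.

**Proposition 3.** *The metric $G$ is smooth, strong and $\mathrm{Diff}^k$-invariant on $\mathcal I^k$. Propositions 1 and 2 and inequality (8) hold on all of $T\mathcal I^k$.*

*Proof.* Write $s=2j-2\theta$ with $j=\lceil s/2\rceil$ and $0\le\theta<1$. Since $s>1$, we have $2\theta<s$. By (14), $L_f^j:H^s\to H^{-2\theta}$ depends smoothly on $f$.

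If $\theta>0$, apply Lemma 4 with $\tau=0$ and $\max(0,2-s)<\sigma<2-2\theta$. It shows that the isomorphism $L_f^\theta:L^2\to H^{-2\theta}$ depends smoothly on $f$. Hence so does
$$L_f^{s/2}=(L_f^\theta)^{-1}L_f^j:H^s\to L^2.$$
The maps $f\mapsto\nabla\in\mathscr L(H^k,H^s)$ and $f\mapsto H\in H^{s-1}$ are smooth as well. When $b>0$,
$$\frac12-\frac1q\le\frac{s-1}{2s}<\frac{s-1}m, \tag{15}$$
so $H^{s-1}\subset L^q$. As $q$ is even, $f\mapsto|H|^q\in L^1$ is smooth. Thus $G$ is smooth.

The estimates extend by density, and (13) shows that $G$ is strong. Invariance is clear for smooth $f$, $h$ and $\varphi$. It extends first to $\varphi\in\mathrm{Diff}^k$ by (C), and then to all $(f,h)$ by (D). ∎

### 3.4 Curves of order at most two

It remains to consider $M=\mathbb R/\mathbb Z$ and $1/2<s\le1$. Put $\rho=|f'|$, $Z=\omega(f)f'$ and $\mathcal D=\rho^{-1}(\partial+Z)$. We identify a one-form with its value on the unit tangent. Then $\nabla h=\mathcal Dh$, $L_f=1-\mathcal D^2$, and
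$$\mathcal E_f(T,T)=\int(|T|^2+|\mathcal DT|^2)\rho\,dx.$$
On $\mathcal B_\Lambda$, this form is uniformly equivalent to the squared $H^1$ norm. So $\mathcal H_f^\sigma=H^\sigma$ uniformly for $0\le\sigma\le1$, and $\mathcal H_f^{-1/2}=H^{-1/2}$ by duality.

By (P), $L_f:H^{3/2}\to H^{-1/2}$ depends smoothly on $f$. Suppose $T\in H^1$ and $L_fT\in H^{-1/2}$. Then $\partial(\mathcal DT)\in H^{-1/2}$, so $\mathcal DT\in H^{1/2}$ and $T\in H^{3/2}$. Hence $\mathcal H_f^{3/2}=H^{3/2}$. Lemma 4 with $\sigma=3/2$, $\tau=s$ and $\theta=s/2$ shows that $G$ is smooth. Invariance, Proposition 1 and (8) extend as before.

Finally, $h'=\rho\,\mathcal Dh-Zh$, and $\|\rho\|_{H^s}+\|Z\|_{H^s}\le C_\Lambda(1+\|f\|_{H^k})$. Both $h$ and $\mathcal Dh$ are bounded in $H^s\cap L^\infty$ by $C_\Lambda\|h\|_{G_f}$. The inequality $\|uv\|_{H^s}\le C(\|u\|_\infty\|v\|_{H^s}+\|v\|_\infty\|u\|_{H^s})$ therefore gives
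$$\|h\|_{H^k}\le C_\Lambda(1+\|f\|_{H^k})\,\|h\|_{G_f}. \tag{16}$$
In particular, $G$ is strong and (13) holds.

## 4. Proof of Theorem 1

We first bound the geometry on metric balls.

**Proposition 4.** *Given $f_0\in\mathcal I^k$ and $R>0$, there are $\Lambda$ and $C$ such that every $f$ with $\operatorname{dist}(f_0,f)<R$ satisfies*
$$f\in\mathcal B_\Lambda,\qquad\|f\|_{H^k}\le C,\qquad\|h\|_{H^k}\le C\|h\|_{G_f}\quad\text{for all }h\in T_f\mathcal I^k.$$

*Proof.* Let $f(t)$ be a path from $f_0$ of length less than $R$. For $X\in TM$, Proposition 1 gives
$$|\partial_tg_f(X,X)|=2|\langle\nabla_X\dot f,df(X)\rangle|\le2c\,\|\dot f\|_{G_f}\,g_f(X,X).$$
Hence $e^{-2cR}g_{f_0}\le g_{f(t)}\le e^{2cR}g_{f_0}$. Integrating (8) then bounds $|f(t)|$. So the path stays in some $\mathcal B_\Lambda$ with $\Lambda=\Lambda(f_0,R)$.

If $s\le1$, the $H^k$ bound follows from (16) and Grönwall's lemma. Assume $s>1$. Take $\varepsilon$ and $C_\Lambda$ from Proposition 2, and put $\delta=\varepsilon/(4C_\Lambda)$. Choose $r_0\le\varepsilon$ with $[df_0]_{r_0}\le\varepsilon/2$.

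Suppose that $[df(t_1)]_r\le\varepsilon/2$ for some $r\le\varepsilon$, and that the path has length at most $\delta$ on $[t_1,t_2]$. As long as $[df(t)]_r<\varepsilon$, estimate (12) gives
$$[df(t)]_r\le\frac\varepsilon2+C_\Lambda\int_{t_1}^t\|\dot f\|_{G_f}\le\frac{3\varepsilon}4 .$$
By continuity, this holds on all of $[t_1,t_2]$. Lemma 1(iii) then gives $[df(t_2)]_{\kappa r}\le\varepsilon/2$, so the hypothesis is restored at scale $\kappa r$.

Since $\delta$ does not depend on the scale, $j=\lceil R/\delta\rceil$ such steps cover the path. Its endpoint satisfies $[df]_{\kappa^jr_0}\le\varepsilon/2$. Lemma 1(i) now bounds $\|f\|_{H^k}$, and (13) gives the last assertion. ∎

**Lemma 5.** *Let $(f_j)_{j\ge1}$ be paths $[0,1]\to\mathcal I^k$ with a common initial point and bounded energy. A subsequence converges in $C([0,1],C^1)$ to a path $f$ in $\mathcal I^k$. The energy of $f$ is at most the lower limit of the energies along this subsequence.*

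*Proof.* By Proposition 4, the paths lie in one $\mathcal B_\Lambda$ and are bounded in $H^1([0,1],H^k)$. A subsequence converges weakly in that space. By the Rellich and Arzelà–Ascoli theorems, it also converges in $C([0,1],H^{k'})$ for every $k'<k$. The limit $f$ takes values in $\mathcal B_{2\Lambda}$.

Choose $s'=k'-1$ close enough to $s$ that $s'>m/2$, that $s'>1$ if $s>1$, and that $H^{s'-1}\subset L^q$ if $b>0$. The last condition can be met by (15). Then $T_j=\nabla^{f_j}\dot f_j$ converges weakly to $T=\nabla^f\dot f$ in $L^2([0,1],H^{s'})$. The sequence $W_j=L_{f_j}^{s/2}T_j$ is bounded in $L^2([0,1],L^2)$, so we may assume $W_j\rightharpoonup W$.

Fix $t$. The forms $\mathcal E_{f_j}$ converge in norm on $H^1$, and the $L^2$ inner products converge in norm. Thus $L_{f_j}^{-1}\to L_f^{-1}$ in $\mathscr L(L^2)$. These operators have spectrum in $[0,1]$ and are self-adjoint for uniformly equivalent inner products. Approximating $x^{s/2}$ by polynomials gives $L_{f_j}^{-s/2}\to L_f^{-s/2}$ in norm, with bounds uniform in $t$.

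By dominated convergence, we can pass to the weak limit in $T_j=L_{f_j}^{-s/2}W_j$. Hence $W=L_f^{s/2}T$.

The three terms of the energy are nonnegative quadratic forms in $\dot f_j$, $T_j$ and $W_j$. These forms converge in norm on the spaces in which their arguments converge weakly. For the middle term, this uses $H_{f_j}\to H_f$ in $C([0,1],L^q)$ and $H^{s'}\subset L^\infty$. Each term is therefore lower semicontinuous. ∎

The next lemma adapts the argument of [13] to real exponents.

**Lemma 6.** *Let $U\subset H^k(M,\mathbb R^p)$ be open and invariant under smooth diffeomorphisms of $M$. Let $F:\mathbb R\times U\to H^k(M,\mathbb R^{p'})$ be smooth, with $F(t,u\circ\varphi)=F(t,u)\circ\varphi$ for all such diffeomorphisms. Then, for every real $l\ge k$, $F$ maps $\mathbb R\times(U\cap H^l)$ continuously into $H^l$.*

*Proof.* Choose finitely many smooth vector fields $X_i$ such that, near each point, $m$ of them are the coordinate fields of a chart. Let $\varphi^i_\tau$ be their flows, and put $\delta^i_\tau u=u\circ\varphi^i_\tau-u$. For $0<\theta<1$ and any $\tau_0>0$, the space $H^{k+\theta}$ is characterized by the equivalent squared norm
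$$\|u\|_{H^k}^2+\sum_i\int_0^{\tau_0}\|\delta_\tau^iu\|_{H^k}^2\,\frac{d\tau}{\tau^{1+2\theta}} .$$
This standard fact follows from interpolation in one direction and from Plancherel's theorem in charts in the other.

Let $(t_j,u_j)\to(t,u)$ in $\mathbb R\times H^{k+\theta}$. Near $(t,u)$, the map $F$ is Lipschitz in $H^k$. Equivariance therefore gives
$$\|\delta^i_\tau F(t_j,u_j)\|_{H^k}\le C\|\delta^i_\tau u_j\|_{H^k}$$
for small $\tau$ and large $j$, and likewise at $(t,u)$. The right sides converge in the weighted $L^2$ space above. For each $\tau$, $\delta^i_\tau F(t_j,u_j)\to\delta^i_\tau F(t,u)$ in $H^k$. Generalized dominated convergence proves the claim for $l<k+1$.

For $l\ge k+1$, differentiating the equivariance gives $X_iF(t,u)=\partial_uF(t,u)X_iu$. The map $(t,u,v)\mapsto\partial_uF(t,u)v$ is again smooth and equivariant. So the claim for $l-1$ implies the claim for $l$. ∎

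**Conclusion of the proof.** Smoothness, strength and invariance were shown in Section 3.

(a) A Cauchy sequence lies in a metric ball, and so do almost minimizing paths between its terms. By Proposition 4, the sequence is Cauchy in $H^k$ and stays in some $\mathcal B_\Lambda$. Its limit is therefore an immersion into $N$. As $G$ is strong, the sequence also converges for the distance.

(b) By (a), the geodesic flow is a smooth map $\mathbb R\times T\mathcal I^k\to T\mathcal I^k$. It commutes with smooth reparametrizations, since these are isometries. Extend it to an invariant open subset of $H^k(M,\mathbb R^{2D})$ using a tubular retraction onto $TN$. Lemma 6 applies to the flow and to all its time derivatives. This proves (b) for finite $l$, and hence for $l=\infty$.

(c) Apply Lemma 5 to an energy-minimizing sequence of paths with the given endpoints.

(e) Choose $\varphi_j\in\mathrm{Diff}^k$ and paths from $f_0$ to $f_1\circ\varphi_j$ whose energies tend to $\operatorname{dist}([f_0],[f_1])^2$. By Lemma 5, along a subsequence $f_1\circ\varphi_j\to f_*\in\mathcal I^k$ in $C^1$, and
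$$\operatorname{dist}(f_0,f_*)\le\operatorname{dist}([f_0],[f_1]).$$
Each $\varphi_j$ is an isometry from $g_{f_1\circ\varphi_j}$ to $g_{f_1}$. The maps $\varphi_j^{\pm1}$ are therefore uniformly Lipschitz for $g_0$. A subsequence converges uniformly to a homeomorphism $\varphi$ with $f_*=f_1\circ\varphi$.

Locally, choose a linear map $\pi:\mathbb R^D\to\mathbb R^m$ for which $\pi f_1$ is a diffeomorphism. Then $\varphi=(\pi f_1)^{-1}\circ\pi f_*$ is $C^1$. Its differential is invertible because $f_*$ is an immersion, so (D) shows that $\varphi$ is of class $H^k$. It preserves orientation if the $\varphi_j$ do. Thus $\varphi\in\mathrm{Diff}^k$ attains the infimum.

(d) By (e), shapes at distance zero coincide. Given a Cauchy sequence of shapes, pass to a subsequence with consecutive distances less than $2^{-j}$. By invariance, it lifts to a sequence in $\mathcal I^k$ with the same property. The lift converges by (a), and hence so does the original sequence.

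(f) Take $\varphi$ from (e) and a minimizing geodesic from $f_0$ to $f_1\circ\varphi$. The projection to $\mathcal S^k$ does not increase length, so the projected path is minimizing. ∎

*Proof of Corollary 1.* Let $G$ be the metric (2) with $a=0$ and $b=1$. Integration by parts gives
$$\|\nabla^jh\|_f^2\le\sqrt m\,\|\nabla^{j-1}h\|_f\|\nabla^{j+1}h\|_f.$$
So $G'$ controls $\|\nabla^jh\|_f$ for all $j\le k$, with constants independent of $f$. Since $(\nabla^*\nabla)^jT$ is, up to sign, a trace of $\nabla^{2j}T$, we get $G\le CG'$ for smooth data.

By (P), $\nabla^k:H^k\to L^2$ depends smoothly on $f$. Thus $G'$ is smooth, strong and invariant, and it satisfies Proposition 4.

In the proof of Lemma 5, (P) shows that the operators $(\nabla^{f_j})^k$ converge in $\mathscr L(H^{k'},H^{k'-k})$, uniformly in $t$, for $k'$ close to $k$. The sequence $(\nabla^{f_j})^k\dot f_j$ is bounded in $L^2([0,1],L^2)$, so it converges weakly to $(\nabla^f)^k\dot f$. Lemma 5 therefore holds for $G'$, and the arguments for (a)–(f) apply. ∎

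## 5. Proof of Theorem 2

Note that $\nu>D/2+1$, so $\|v\|_{C^1}\le c_V\|v\|_V$ for a fixed constant $c_V$.

**Lemma 7.** *The form $G^V$ is a smooth invariant metric on the open set of embeddings in $\mathcal I^k$.*

*Proof.* Fix an embedding $f$. We first show that $\mathcal R v=v\circ f$ is bounded from $V$ onto $H^k(M,\mathbb R^D)$.

In a chart centered at a given point, the trace theorem provides $F\in H^\nu(\mathbb R^m\times\mathbb R^{D-m},\mathbb R^D)$ with $F(x,0)=f(x)$ near $0$. After adding a term linear in the second variable, we may assume that $dF(0)$ is invertible. By (D), $F$ is a local change of coordinates that preserves $H^\nu$. Since $f$ is an embedding, a small neighborhood of $F(0)$ meets $f(M)$ only in this sheet. In these coordinates, $\mathcal R$ is the flat trace operator. A partition of unity gives boundedness and a bounded right inverse $S$.

For $f'$ near $f$, the map $\psi=\mathrm{id}+S(f'-f)$ is an $H^\nu$ diffeomorphism of $\mathbb R^D$ with $\psi\circ f=f'$. Define $A_\psi:V\to V^*$ as the symmetric operator with
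$$(A_\psi w\mid w)=\|w\circ\psi^{-1}\|_V^2.$$
For real $\nu>D/2+1$, this right-invariant metric on the group of $H^\nu$ diffeomorphisms is smooth and strong [2]. Substituting $w=v\circ\psi$ gives
$$G^V_{f'}(h,h)=\min_{\mathcal Rw=h}(A_\psi w\mid w)=\big((\mathcal RA_\psi^{-1}\mathcal R^*)^{-1}h\mid h\big),$$
which is smooth in $f'$. Invariance follows from the definition. ∎

Thus $G+G^V$ is smooth, strong and invariant. It dominates $G$, so Proposition 4 holds on its balls.

Along a path of length less than $R$, write $\dot f=v\circ f$ with $v$ of minimal norm. Then
$$|\partial_t(f(x)-f(y))|\le c_V\|v\|_V\,|f(x)-f(y)|,$$
and Grönwall's lemma gives
$$|f(t,x)-f(t,y)|\ge e^{-c_VR}\,|f(0,x)-f(0,y)|.$$
This inequality survives uniform limits. All limits constructed in Section 4 are therefore embeddings.

It remains to check lower semicontinuity of the added term in Lemma 5. The minimal fields $v_j$ with $\dot f_j=v_j\circ f_j$ are bounded in $L^2([0,1],V)$, so a subsequence converges weakly to some $v$. We have
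$$\|v_j\circ f_j-v_j\circ f\|_\infty\le c_V\|v_j\|_V\|f_j-f\|_\infty,$$
and the right side tends to zero in $L^2([0,1])$. Passing to the weak limit gives $\dot f=v\circ f$. Hence
$$\int_0^1G_f^V(\dot f,\dot f)\,dt\le\int_0^1\|v\|_V^2\,dt\le\liminf_j\int_0^1G^V_{f_j}(\dot f_j,\dot f_j)\,dt .$$
The arguments for (a)–(f) now apply unchanged. ∎

## 6. Discussion

We have proved the conjecture of [6] in every dimension, for every target of bounded geometry and at every real order $k>m/2+1$. The mean curvature weights are needed only in Proposition 1. Once the embedding constant is fixed, each rescaling allows the same additional path length, so no degeneration occurs at finite distance.

The conjecture does not prescribe how the weight enters. The additive weight $|H|^q|\nabla h|^2$ covers all orders when $m$ is even. When $m\ge3$ is odd, it covers $k\ge(m+3)/2$, which includes all admissible integer orders. In the remaining range we rely on the potential $|H|^2$ inside $L_f$, which keeps the metric smooth.

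We have not characterized the weights that give completeness, a separate question raised in [6]. For a curved target, the metric of Theorem 2 depends on the chosen embedding of $N$ in $\mathbb R^D$, whereas that of Theorem 1 is intrinsic.
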